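\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\pom}{\partial\Omega}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Carleson--Garnett interpolation problem]
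{The Carleson--Garnett interpolation problem in higher dimensions and without connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sequence in the upper half-plane is interpolating for bounded harmonic functions if and only if it is separated and satisfies Carleson's packing condition. In 1975 Carleson and Garnett proved that both conditions are necessary in $\mathbb{R}^{n+1}_+$, $n\ge2$, and left their sufficiency open. We show that they are not sufficient. In fact, there is a separated Carleson sequence on which no nonzero bounded harmonic function vanishes. Such sequences exist in every open set of $\mathbb{R}^{n+1}$, $n\ge2$, with Ahlfors-David regular boundary, without any connectivity assumption. If the boundary is rectifiable, they also exist for Kenig-Pipher operators and their Fefferman-Kenig-Pipher perturbations. Finally, for any real elliptic operator, we show that Carleson sequences are uniformly finite unions of interpolating sequences precisely when the elliptic measure has the weak-$A_\infty$ property.
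\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}\label{sec:intro}

Carleson packing conditions measure how much freedom a bounded solution of an elliptic equation has. Let $\Omega\subset\ree$ be an open set with Ahlfors-David regular boundary and the corkscrew condition. By \cite{HMM,GMT}, bounded harmonic functions in $\Omega$ satisfy Carleson measure estimates if and only if $\pom$ is uniformly rectifiable. In that case a bounded harmonic function can oscillate by a fixed amount only on a Carleson family of Whitney balls. Cao, Hidalgo-Palencia, and Martell \cite{CHM} developed this theory for general real operators, with no connectivity. They showed that a partial form of these estimates is equivalent to a corona decomposition for the elliptic measure, that it is stable under Fefferman-Kenig-Pipher perturbations, and that it characterizes uniform rectifiability for a natural class of coefficients. We refer to \cite{Tol} for a recent survey of the area.

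In both \cite{GMT} and \cite{CHM} the corona decomposition comes from an interpolation argument. One builds bounded solutions with prescribed behavior near a family of points, and concludes that the family packs. Garnett \cite{Gar2} made this link with interpolating sequences explicit. The converse question is whether packing is the \emph{only} restriction: can bounded solutions be prescribed at will on a separated Carleson family? This question is much older, and it is the subject of this paper.

Write $\delta(X)=\dist(X,\pom)$ and
\[
d(Z,Z'):=\frac{|Z-Z'|}{\min\{\delta(Z),\delta(Z')\}},\qquad Z,Z'\in\Omega.
\]
In the half-space, $d$ is small or large exactly when the hyperbolic distance is. For a countable set $S\subset\Omega$, which we also call a sequence, let
\[
\sep(S):=\inf_{\substack{Z,Z'\in S\\ Z\ne Z'}}d(Z,Z'),
\qquad
\|S\|_{\C}:=\sup_{\substack{x\in\pom\\ r>0}}\frac1{r^n}\sum_{Z\in S\cap B(x,r)}\delta(Z)^n .
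\]
We say that $S$ is \emph{separated} if $\sep(S)>0$, and \emph{Carleson} if $\|S\|_\C<\infty$. It is \emph{interpolating} for an operator $L$ if every bounded function on $S$ is the restriction of a bounded solution of $Lu=0$ in $\Omega$. When no operator is mentioned, $L$ is the Laplacian.

In the half-plane, $S$ is interpolating if and only if it is separated and Carleson. This is Garnett's harmonic version \cite{Gar1} of Carleson's theorem \cite{Car}. In $\ree_+$, $n\ge2$, Carleson and Garnett \cite{CG} proved that interpolating sequences are separated and Carleson, and that separated Carleson sequences are finite unions of interpolating ones. They left open whether every separated Carleson sequence is itself interpolating. See \cite{Ama,Dya} for related work and \cite{BN} for a later account of the problem. To the best of our knowledge it has remained open. Our first result gives a negative answer in every dimension $n\ge2$.

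\begin{theorem}\label{thm:half}
Let $n\ge2$. There exist a sequence $S=\{Z_j\}_j=\{(z_j,t_j)\}_j$ in $\ree_+$ and a constant $\theta\in(0,1)$ with the following properties:
\begin{enumerate}
\item[(a)] $S$ is separated and Carleson. Moreover, $\inf_{k\ne j}d(Z_j,Z_k)\to\infty$ as $j\to\infty$.
\item[(b)] Let $u$ be a bounded harmonic function or, more generally, the Poisson integral of a function in $L^q(\R^n)$, $1<q\le\infty$. If $u(Z_j)=0$ for all but finitely many $j$, then $u\equiv0$. In particular, $S$ is not interpolating.
\item[(c)] The sequence $\{(z_j,\theta t_j)\}_j$ is interpolating.
\end{enumerate}
\end{theorem}

Part (b) says that there is no substitute for Blaschke products: even the data $1,0,0,\dots$ cannot be interpolated. We do not obtain a description of the interpolating sequences. However, (b) and (c) show that no such description can be stable under moving the points a bounded hyperbolic distance, even within the class of separated sequences.

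The same phenomenon takes place throughout the setting of \cite{CHM}, and the corkscrew condition is not needed. Given a matrix $A$ and $X\in\Omega$, let $\osc(A,X)$ be the \emph{mean} oscillation of $A$ on $B(X,\delta(X)/2)$. We also write $\sigma:=\mathcal H^n|_{\pom}$.

\begin{theorem}\label{thm:rough}
Let $\Omega\subset\ree$, $n\ge2$, be an open set with Ahlfors-David regular boundary, and let $L=-\dv(A\nabla)$ be a real, uniformly elliptic operator, possibly non-symmetric. Assume one of the following:
\begin{enumerate}
\item[(a)] $L$ is the Laplacian.
\item[(b)] $\pom$ is rectifiable and
\begin{equation}\label{eq:KP}
\sup_{\substack{x\in\pom\\0<r<\diam(\pom)}}\frac1{r^n}\iint_{B(x,r)\cap\Omega}\frac{\osc(A,X)^2}{\delta(X)}\,dX<\infty.
\end{equation}
\end{enumerate}
Then for every $\kappa\ge1$ there is a sequence $S\subset\Omega$, with $\sep(S)\ge\kappa$ and $\|S\|_\C\le C$, such that every bounded solution of $Lu=0$ which vanishes at all but finitely many points of $S$ is identically zero. The constant $C$ depends only on $n$, ellipticity, and the Ahlfors-David regularity constant.
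\end{theorem}

By Poincar\'e's inequality, \eqref{eq:KP} holds for Kenig-Pipher operators, and it is clearly preserved by Fefferman-Kenig-Pipher perturbations. It therefore holds for all the operators in \cite[Theorem~1.6]{CHM}. According to that theorem, if one of them satisfies Carleson measure estimates in a corkscrew set, then $\pom$ is uniformly rectifiable. Thus Theorem~\ref{thm:rough} applies whenever those estimates hold.

Our last result determines when the positive theorem of \cite{CG} survives. The operator is now arbitrary, and $\omega_L$ denotes its elliptic measure. We say that $S$ has \emph{interpolation constant at most $M$} if all data bounded by $1$ are attained by solutions bounded by $M$.

\begin{theorem}\label{thm:union}
Let $\Omega\subset\ree$, $n\ge2$, be an open set with Ahlfors-David regular boundary, and assume that $\Omega$ is bounded or $\pom$ is unbounded. For any real uniformly elliptic operator $L=-\dv(A\nabla)$, the following are equivalent:
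\begin{enumerate}
\item[(a)] For every $\eps>0$ there is $\eta>0$ such that $\omega_L^X(E)\le\eps$ whenever $X\in\Omega$ and $E\subset\pom$ is a Borel set with $\sigma(E)\le\eta\,\delta(X)^n$.
\item[(b)] For every $C_0$ there are $m$ and $M$ such that every $S\subset\Omega$ with $\|S\|_\C\le C_0$ is the union of $m$ sequences with interpolation constant at most $M$.
\end{enumerate}
\end{theorem}

Condition (a) is one of the known forms of the weak-$A_\infty$ property, taken over all poles \cite{BL,HL}. For the Laplacian in a corkscrew set it amounts to uniform rectifiability together with the weak local John condition \cite{AHMMT}.

Let us describe the method. By duality, we have to approximate a given function in $L^1$ by Poisson kernels whose poles satisfy the Carleson condition with a fixed constant. We subtract kernels generation after generation. A kernel with a very low pole looks like a multiple of $|x|^{-n-1}$, and
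\[
\int_{\R^n}\log\big|1-|x|^{-n-1}\big|\,dx<0\qquad\text{exactly when }n\ge2.
\]
Hence such kernels can decrease $\int|f|^p$ for small $p>0$, however low the poles are. This fact, and the idea of iterating it, come from the counterexamples on harmonic gradients of Wolff \cite{Wol}, Aleksandrov and Kargaev \cite{AK}, and Bourgain and Wolff \cite{BW}. Used as it stands, the iteration makes the $L^1$ norm grow. The new step is to tie the height of each pole to the local size of the remainder $f$: the height is proportional to $|f|^{1/(n+1)}$. With this choice the remainder stays bounded by $1$, so that it tends to zero in $L^1$. At the same time, the Carleson sum of each generation is dominated by the decrease in $\int|f|^p$, and so it telescopes.

Section~\ref{sec:pre} collects notation and background. Section~\ref{sec:half} contains the construction and the proof of Theorem~\ref{thm:half}, which relies on no deep result. In Section~\ref{sec:rough} we transplant the construction to rough sets and obtain Theorem~\ref{thm:rough}. Theorem~\ref{thm:union} is proved in Section~\ref{sec:union}.

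\section{Preliminaries}\label{sec:pre}

\subsection{Notation and definitions}

\begin{itemize}
\item A closed set $\pom$ is \emph{Ahlfors-David regular} (ADR) if $\sigma(\Delta(x,r))\approx r^n$ for $x\in\pom$ and $0<r<2\diam(\pom)$, where $\Delta(x,r):=B(x,r)\cap\pom$.
\item The matrix $A$ is real and measurable, with $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|A|\le\Lambda$. Solutions are weak solutions, taken to be continuous.
\item Unless stated otherwise, constants depend only on $n$, $\Lambda$, and the ADR constant. In Section~\ref{sec:half} they depend only on $n$.
\item For $X,Y,Z\in\Omega$, we let $\hat x,\hat y,\hat z\in\pom$ be nearest boundary points. The cone of aperture $N$ at $x\in\pom$ is $\Gamma_N(x):=\{X\in\Omega:|X-x|<N\delta(X)\}$.
\item The \emph{mass} of $S\subset\Omega$ is $\m(S):=\sum_{Z\in S}\delta(Z)^n$.
\item For $Z=(z,t)\in\ree_+$, the Poisson kernel $P_Z$ is a constant multiple of $t^{-n}K_Z$, where
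\[
K_Z(x):=\big(1+|x-z|^2/t^2\big)^{-\frac{n+1}2}.
\]
Dyadic cubes in $\R^n$ are half-open, $\ell(Q)$ is the side length of $Q$, and $Q_0:=[0,1)^n$.
\end{itemize}

\subsection{PDE estimates}

We use freely Harnack's inequality, interior H\"older continuity, and the maximum principle. We also need the following standard facts on elliptic measure when $\pom$ is ADR; see \cite{HKM} and \cite[Section~2.3]{CHM}.

We have $\omega_L^X(\pom)\le1$, with equality if $\Omega$ is bounded or $\pom$ is unbounded. If $K\subset\pom$ is compact, the solution $X\mapsto\omega_L^X(K)$ tends to $0$ at the points of $\pom\setminus K$ and at infinity. By Bourgain's estimate and Harnack's inequality, there is $b>0$ such that
\begin{equation}\label{eq:Bourgain}
\omega_L^X(\pom)\ge4b\qquad\text{if }\delta(X)\le2\diam(\pom).
\end{equation}
By H\"older continuity at the boundary, there is $\gamma>0$ such that
\begin{equation}\label{eq:Holder}
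\omega_L^X\big(\pom\setminus B(X,N\delta(X))\big)\le CN^{-\gamma},\qquad X\in\Omega,\ N\ge2.
\end{equation}

The next result is needed only for part (a) of Theorem~\ref{thm:rough}.

\begin{theorem}[{\cite[Theorem~1.1]{AHM3TV}}]\label{thm:seven}
Let $\Omega\subsetneq\ree$ be open and connected, with harmonic measure $\omega$. Let $E\subset\pom$ satisfy $\mathcal H^n(E)<\infty$. If $\omega$ is absolutely continuous with respect to $\mathcal H^n$ on $E$, then $\omega$-almost all of $E$ can be covered by countably many $n$-dimensional Lipschitz graphs.
\end{theorem}

\subsection{Auxiliary results}

The first lemma is a classical criterion for interpolation (cf.~\cite{CG}).

\begin{lemma}\label{lem:disjoint}
Suppose that there are pairwise disjoint Borel sets $E_Z\subset\pom$, $Z\in S$, with $\omega_L^Z(E_Z)\ge4/5$. Then $S$ has interpolation constant at most $5/3$.
\end{lemma}

\begin{proof}
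For $w\in\ell^\infty(S)$ let $u_w(X):=\sum_Zw_Z\,\omega_L^X(E_Z)$. Then $|u_w|\le\|w\|_\infty$ and $|u_w(Z)-w_Z|\le\frac25\|w\|_\infty$. Hence $w\mapsto u_w|_S$ is invertible on $\ell^\infty(S)$, and its inverse has norm at most $5/3$.
\end{proof}

The second lemma allows us to join finite sets of rapidly decreasing mass.

\begin{lemma}\label{lem:glue}
Let $\kappa\ge1$ and $h_0>0$. Let $S^1,S^2,\dots\subset\Omega$ be finite and nonempty, with $\|S^i\|_\C\le C_0$. Write $h_i:=\min_{S^i}\delta$ and assume that
\begin{equation}\label{eq:glue}
\m(S^i)\le2^{-i}\Big(\frac{h_{i-1}}{\kappa+i+1}\Big)^n,\qquad i\ge1.
\end{equation}
Then $\|\bigcup_iS^i\|_\C\le C_0+1$. Moreover, $d(Z,Z')\ge\kappa+i$ if $Z\in S^i$ and $Z'\in S^j$ with $j<i$.
\end{lemma}

\begin{proof}
By \eqref{eq:glue}, $\delta\le h_{i-1}/(\kappa+i+1)$ on $S^i$. So $h_i$ decreases to $0$, and
\[
|Z-Z'|\ge\delta(Z')-\delta(Z)\ge(\kappa+i)\,\delta(Z).
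\]
Given $B(x,r)$ with $x\in\pom$, let $i\ge1$ be the first index with $h_i<r$. The sets $S^j$ with $j<i$ miss the ball. The set $S^i$ contributes at most $C_0r^n$, and each $S^j$ with $j>i$ has mass at most $2^{-j}r^n$.
\end{proof}

\section{Proof of Theorem \ref{thm:half}}\label{sec:half}

Theorem~\ref{thm:half} will follow from a statement about finite sets. Its main feature is that the constant $C$ does not depend on $\eta$.

\begin{proposition}\label{prop:main}
Let $n\ge2$. There is $C=C(n)$ with the following property. For every $\eta\in(0,\frac12)$ there is a finite set $S\subset Q_0\times(0,1)$ with
\[
\sep(S)\ge\eta^{-1},\qquad\|S\|_\C\le C,\qquad\m(S)\le\eta,
\]
and a linear combination $\Phi$ of the kernels $P_Z$, $Z\in S$, such that
\[
\|\one_{Q_0}-\Phi\|_{L^r(\R^n)}\le\eta,\qquad1\le r\le\eta^{-1}.
\]
\end{proposition}

\subsection{One generation of poles}

For $0\le\eps\le1$ set
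\[
\beta_\eps(w):=(|w|^2+\eps^2)^{-\frac{n+1}2},\qquad w\in\R^n.
\]
The case $\eps=0$ of the next lemma is the observation behind \cite{AK,BW}. We need it uniformly for $0\le\eps\le1$.

\begin{lemma}\label{lem:gain}
Let $n\ge2$. There are $p\in(0,\frac n{n+1})$ and $c_0>0$ such that
\[
J(\eps):=\int_{\R^n}\big(|1-\beta_\eps(w)|^p-1\big)\,dw\le-2c_0,\qquad0\le\eps\le1.
\]
\end{lemma}

\begin{proof}
Let $v_n$ be the volume of the unit ball of $\R^n$, and let $\alpha=(n+1)/n$. Substitute $s=|w|^n$, integrate by parts, and then put $y=s^\alpha$. This gives
\begin{align*}
\int_{\R^n}\log|1-\beta_0|\,dw
&=v_n\int_0^\infty\log|1-s^{-\alpha}|\,ds\\
&=v_n\ \mathrm{p.v.}\!\int_0^\infty\frac{y^{1/\alpha-1}}{1-y}\,dy
=v_n\,\pi\cot\frac{\pi n}{n+1},
\end{align*}
which is negative because $n\ge2$. The function $|1-\beta_0|^p-1$ is integrable for $0<p<n/(n+1)$, and $(y^p-1)/p$ decreases to $\log y$ as $p\downarrow0$. By monotone convergence we can fix $p$ with $J(0)<0$.

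Let $\phi(\rho):=|1-\rho^{-n-1}|^p-1$. This function is positive for $\rho<\rho_0:=2^{-1/(n+1)}$ and negative for $\rho>\rho_0$. The substitution $\rho^2=|w|^2+\eps^2$ yields
\[
J(\eps)=nv_n\int_0^\infty\phi(\rho)\,h_\eps(\rho)\,\rho^{n-1}\,d\rho,
\qquad
h_\eps(\rho):=\Big(1-\frac{\eps^2}{\rho^2}\Big)^{\frac{n-2}2}\one_{\{\rho>\eps\}} .
\]
If $\eps\ge\rho_0$, then $J(\eps)<0$ at once. If $\eps<\rho_0$, we use that $h_\eps$ is nondecreasing, so that $\phi\,h_\eps\le h_\eps(\rho_0)\,\phi$. Hence $J(\eps)\le h_\eps(\rho_0)J(0)<0$. Finally, $J$ is continuous on $[0,1]$ by dominated convergence, and the lemma follows.
\end{proof}

\begin{remark}
If $n=1$, then $\int_\R\log|1-\beta_\eps|\,dw=-2\pi\eps$. The gain is then proportional to the height of the pole, as Jensen's formula predicts. Lemma~\ref{lem:gain} is the only place in this section where $n\ge2$ is used.
\end{remark}

From now on $p$ and $c_0$ are fixed. Given $a\in(0,1)$ and $0<|\lambda|\le1$, define the periodic function
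\[
\mu_\lambda(y):=1-\sum_{v\in\mathbb Z^n}\beta_\eps\Big(\frac{y-v}a\Big),
\qquad\text{where }\eps:=|\lambda|^{\frac1{n+1}}.
\]

\begin{lemma}\label{lem:periodic}
There is $a_0=a_0(n)\in(0,\frac14)$ such that, if $0<a\le a_0$ and $0<|\lambda|\le1$, then
\[
|\lambda\mu_\lambda|\le1\qquad\text{and}\qquad\int_{[-\frac12,\frac12]^n}|\mu_\lambda|^p\,dy\le1-c_0a^n.
\]
\end{lemma}

\begin{proof}
On $[-\frac12,\frac12]^n$ write $\mu_\lambda(y)=1-\beta_\eps(y/a)-\tau(y)$. Here $\tau$ is the sum over $v\ne0$, so $0\le\tau\le Ca^{n+1}\le\frac12$ if $a_0$ is small. Our choice of $\eps$ gives $|\lambda|\beta_\eps\le1$. Thus
\[
1\ge|\lambda|\,\mu_\lambda\ge|\lambda|(1-\tau)-1\ge-1.
\]

If $|y|\le2a$, then $|\mu_\lambda|^p\le|1-\beta_\eps(y/a)|^p+\tau^p$. If $|y|>2a$, then $\beta_\eps(y/a)\le\frac18$, and hence $0<\mu_\lambda\le1-\beta_\eps(y/a)$. Moreover,
\[
\int_{|w|\ge1/(2a)}\big(1-|1-\beta_\eps|^p\big)\,dw\le\int_{|w|\ge1/(2a)}\beta_0\,dw\le Ca.
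\]
Altogether,
\[
\int_{[-\frac12,\frac12]^n}\big(|\mu_\lambda|^p-1\big)\,dy\le a^n\big(J(\eps)+Ca+Ca^{(n+1)p}\big).
\]
By Lemma~\ref{lem:gain}, this is at most $-c_0a^n$ if $a_0$ is small enough.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Set $a:=\min\{a_0,\eta\}$, and take $\lambda_0\in(0,1]$ with $\lambda_0^p\le c_0\eta$. Write $\|f\|_*:=\max\{\|f\|_1,\|f\|_{1/\eta}\}$. This norm dominates $\|f\|_r$ for $1\le r\le1/\eta$.

\smallskip
\noindent\emph{Step 1: The iteration.}
We construct functions $f_k$ which vanish off $Q_0$, satisfy $|f_k|\le1$, and are constant on the dyadic cubes of some side length $\ell_k$. We start with $f_0:=\lambda_0\one_{Q_0}$ and $\ell_0:=1$.

Suppose that $f_k\not\equiv0$ is given, and let $s_k\le\ell_k$ be a small dyadic number to be chosen. We call the dyadic cubes of side $s_k$ \emph{cells}. Let $R$ be a cell, with center $z_R$, on which $f_k=\lambda\ne0$. We place above it the pole
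\[
Z_R:=(z_R,t_R),\qquad t_R:=a\,s_k\,|\lambda|^{\frac1{n+1}},
\]
and we define
\[
g_k(x):=\lambda\,\mu_\lambda\Big(\frac{x-z_R}{s_k}\Big),\qquad x\in R.
\]
On the remaining cells we place no pole and set $g_k:=0$. Let $S_k$ be the finite set of all these poles, and let
\[
\Phi_k:=\sum_{Z_R\in S_k}\sgn\big(f_k(z_R)\big)\,K_{Z_R}.
\]

We claim that $\|f_k-\Phi_k-g_k\|_*\to0$ as $s_k\to0$. Fix one of the finitely many dyadic cubes $Q$ of side $\ell_k$ on which $f_k=\lambda\ne0$. Write $s=s_k$, $\eps=|\lambda|^{1/(n+1)}$, and $t=a\eps s$. Then
\[
K_{(z,t)}(x)=|\lambda|\,\beta_\eps\Big(\frac{x-z}{as}\Big).
\]
If $z$ runs over the centers of all the cells of $\R^n$, it follows that
\[
\lambda\one_Q-\sgn(\lambda)\sum_{z\in Q}K_{(z,t)}-g_k\one_Q
=\sgn(\lambda)\Big(\one_Q\sum_{z\notin Q}K_{(z,t)}-\one_{\R^n\setminus Q}\sum_{z\in Q}K_{(z,t)}\Big).
\]
Call this function $e_Q$. In both sums on the right, $|x-z|\ge\max\{s/2,\dist(x,\partial Q)\}$. Also, $K_{(z,t)}(x)\le(s/|x-z|)^{n+1}$. Hence
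\[
|e_Q(x)|\le\frac{Cs}{s+\dist(x,\partial Q)}\quad\text{for all }x,
\qquad
|e_Q(x)|\le\frac{s\,|Q|}{\dist(x,Q)^{n+1}}\quad\text{for }x\notin\overline Q.
\]
By dominated convergence, $\|e_Q\|_*\to0$ as $s\to0$. Summing over $Q$ proves the claim. We now fix $s_k$ so that $\|f_k-\Phi_k-g_k\|_*\le2^{-k-3}\eta\lambda_0$.

Next, take a dyadic number $\ell_{k+1}$ with
\begin{equation}\label{eq:scales}
\ell_{k+1}\le a\min\{t_R:Z_R\in S_k\}\le s_k .
\end{equation}
The restriction of $g_k$ to a cell extends continuously to its closure. On each dyadic cube of side $\ell_{k+1}$, let $f_{k+1}$ be the value of this extension at a point of the closed cube where its modulus is least. Then $|f_{k+1}|\le|g_k|$. If $\ell_{k+1}$ is small enough, we also have $\|f_{k+1}-g_k\|_*\le2^{-k-3}\eta\lambda_0$. Consequently,
\begin{equation}\label{eq:error}
\|f_k-f_{k+1}-\Phi_k\|_*\le2^{-k-2}\eta\lambda_0 .
\end{equation}
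By Lemma~\ref{lem:periodic}, $|f_{k+1}|\le1$ and
\begin{equation}\label{eq:decay}
\int_R|f_{k+1}|^p\le(1-c_0a^n)\int_R|f_k|^p\qquad\text{for every cell }R.
\end{equation}
This completes the inductive step.

\smallskip
\noindent\emph{Step 2: Approximation.}
Since $|f_k|\le1$, for every $r\ge1$ we have
\[
\int|f_k|^r\le\int|f_k|^p\le(1-c_0a^n)^k .
\]
Hence there is a first $N$ with $\|f_N\|_*\le\eta\lambda_0/2$, and we stop there. Let
\[
S:=\bigcup_{k<N}S_k,\qquad\Phi:=\lambda_0^{-1}\sum_{k<N}\Phi_k .
\]
Summing \eqref{eq:error} gives $\|\one_{Q_0}-\Phi\|_*\le\eta$.

\smallskip
\noindent\emph{Step 3: Separation.}
Two poles of $S_k$ are at distance at least $s_k$, and their heights are at most $as_k$. So $d\ge1/a$ for such a pair. Suppose now that $(z,t)\in S_i$ and $(z',t')\in S_k$ with $i<k$. By \eqref{eq:scales}, $t'\le as_k\le a\ell_{i+1}\le a^2t$, so $d\ge a^{-2}-1\ge1/a$. Thus $\sep(S)\ge1/a\ge1/\eta$.

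\smallskip
\noindent\emph{Step 4: The Carleson condition.}
Let $Z_R\in S_k$, and let $\lambda$ be the value of $f_k$ on $R$. Using $|\lambda|\le1$, $p<n/(n+1)$, and \eqref{eq:decay}, we obtain
\[
t_R^n=a^n|\lambda|^{\frac n{n+1}}|R|\le a^n\int_R|f_k|^p\le\frac1{c_0}\int_R\big(|f_k|^p-|f_{k+1}|^p\big).
\]
A dyadic cube $Q$ with $\ell(Q)\ge s_k$ is a union of cells of generation $i$, for every $i\ge k$. We may therefore sum over cells and telescope:
\begin{equation}\label{eq:telescope}
\sum_{k\le i<N}\ \sum_{(z,t)\in S_i,\ z\in Q}t^n\le\frac1{c_0}\int_Q|f_k|^p\le\frac{|Q|}{c_0}.
\end{equation}
With $Q=Q_0$ and $k=0$, the first inequality gives $\m(S)\le\lambda_0^p/c_0\le\eta$.

Now let $Q$ be any dyadic cube, and consider the box $Q\times(0,\ell(Q)]$. Let $k$ be the first index with $s_k\le\ell(Q)$, and put $k=N$ if there is none. The generations $i\ge k$ are controlled by \eqref{eq:telescope}. Generation $k-1$ has at most one pole above $Q$, because $Q$ lies in one of its cells. If that pole is in the box, it contributes at most $|Q|$. For $i\le k-2$, \eqref{eq:scales} shows that the heights in $S_i$ are at least $\ell_{i+1}\ge s_{k-1}>\ell(Q)$, so these poles miss the box. Thus the part of $S$ in the box has mass at most $(1+c_0^{-1})|Q|$. Every half-ball is covered by $2^n$ boxes of comparable size, so $\|S\|_\C\le C(n)$. \qed

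\subsection{Proof of parts (a) and (b)}

Fix $\kappa\ge2$, to be chosen in the proof of (c). List the dyadic cubes of $\R^n$ as $Q_1,Q_2,\dots$, in such a way that each one appears infinitely often. Let $S^i$ be the set given by Proposition~\ref{prop:main} for a parameter $\eta_i$, translated and dilated so that $Q_0$ becomes $Q_i$. Then $\m(S^i)\le\eta_i|Q_i|$. We can therefore choose $\eta_i\le1/(\kappa+i)$ inductively so that \eqref{eq:glue} holds with $h_0=1$.

Let $S:=\bigcup_iS^i$. By Lemma~\ref{lem:glue}, $\|S\|_\C\le C(n)$, with a constant independent of $\kappa$. Moreover, $d(Z,Z')\ge\kappa+i$ for $Z\in S^i$ and every other $Z'\in S$. This proves (a).

Recall that every bounded harmonic function is the Poisson integral of a bounded function. Let $u$ be the Poisson integral of $g\in L^q$, $1<q\le\infty$, and suppose that $u$ vanishes on $S^i$ for all large $i$. For such $i$, the function $g$ annihilates every combination of the kernels $P_Z$, $Z\in S^i$. As soon as $q'\le1/\eta_i$, Proposition~\ref{prop:main} gives
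\[
\Big|\int_{Q_i}g\Big|\le\eta_i\,|Q_i|^{1/q'}\|g\|_q .
\]
Each dyadic cube is listed infinitely often, so $g$ has integral zero on all of them. Hence $g=0$, and (b) follows. \qed

\subsection{Proof of part (c)}

Let $Z_j':=(z_j,\theta t_j)$ and $\Delta_j:=\{x:|x-z_j|<N\theta t_j\}$. We fix $N=N(n)\ge1$ so that $\int_{\Delta_j}P_{Z_j'}\ge9/10$. The sets
\[
E_j:=\Delta_j\setminus\bigcup\{\Delta_k:k\ne j,\ t_k\le t_j\}
\]
are pairwise disjoint. Assume that $\theta\le1/(2N)$ and $\kappa\ge2/\theta$.

Suppose that $k\ne j$, that $t_k\le t_j$, and that $\Delta_k$ meets $\Delta_j$. Then $|z_k-z_j|<2N\theta t_j\le t_j$, so $|Z_k-Z_j|\le2t_j$. Separation forces $t_k\le2t_j/\kappa\le\theta t_j$. Therefore $Z_k\in B((z_j,0),3N\theta t_j)$. Using $P_{Z_j'}\le C(\theta t_j)^{-n}$ and the Carleson condition, we get
\[
\int_{\Delta_j\setminus E_j}P_{Z_j'}\le C(\theta t_j)^{-n}\,(N\theta)^n\,\|S\|_\C\,(3N\theta t_j)^n\le C(n)\,\theta^n .
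\]
We choose $\theta=\theta(n)$ so that this is at most $1/10$, and then take $\kappa=2/\theta$. Lemma~\ref{lem:disjoint} shows that $\{Z_j'\}_j$ is interpolating. \qed

\section{Proof of Theorem \ref{thm:rough}}\label{sec:rough}

The plan is to work on a thin layer $\{\delta=s\}$. Where the boundary is nearly flat, we insert copies of the sets from Proposition~\ref{prop:main}. Elsewhere the elliptic measure is singular, and single points of small total mass will be enough.

\subsection{Flat points}

\begin{definition}
We say that $x\in\pom$ is \emph{flat} if the following two conditions hold.
\begin{enumerate}
\item[(i)] As $r\to0$, the sets $(\pom-x)/r$ converge to a hyperplane, locally in the Hausdorff distance.
\item[(ii)] For every $N$ there is $\rho>0$ such that
\[
\iint_{\Gamma_N(x)\cap B(x,\rho)}\osc(A,X)^2\,\delta(X)^{-n-1}\,dX<\infty.
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:dichotomy}
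Under the hypotheses of Theorem~\ref{thm:rough}, for every $X\in\Omega$ the measure $\omega_L^X$ is carried by the union of a Borel set of flat points and a Borel set of $\sigma$-measure zero.
\end{lemma}

\begin{proof}
Split $\pom$ into a rectifiable Borel set $E_r$ and a purely unrectifiable one $E_u$. At $\sigma$-a.e.\ point of $E_r$, the rescalings of $\sigma$ converge to a flat measure (see \cite[Chapter~16]{Mat}). By the ADR property their supports converge as well, which is (i). Condition (ii) is trivial for the Laplacian. Under \eqref{eq:KP} it holds $\sigma$-a.e.\ by Fubini's theorem, since $\sigma(\{x:X\in\Gamma_N(x)\})\le C(N\delta(X))^n$. Thus $\sigma$-a.e.\ point of $E_r$ is flat. This settles case (b), where $\sigma(E_u)=0$.

In case (a), let $E_0$ be a $\sigma$-null Borel set carrying the singular part of $\omega_L^X$. We apply Theorem~\ref{thm:seven} to the component of $\Omega$ containing $X$, and to the bounded pieces of $E_u\setminus E_0$ in its boundary. It gives $\omega_L^X(E_u\setminus E_0)=0$.
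\end{proof}

\begin{lemma}\label{lem:good}
There are $C_1\ge1$ and $c_1\in(0,1)$, depending only on $n$ and $\Lambda$, with the following property. Say that $Y\in\Omega$ is \emph{$\eta$-good} if there is a finite set $S_Y\subset\Omega\cap B(Y,C_1\delta(Y))$ such that
\begin{equation}\label{eq:good1}
\sep(S_Y)\ge\eta^{-1},\qquad\|S_Y\|_\C\le C_1,\qquad\m(S_Y)\le\eta\,\delta(Y)^n,
\end{equation}
and
\begin{equation}\label{eq:good2}
|u(Y)|\le1-c_1\quad\text{whenever $Lu=0$ and $|u|\le1$ in $\Omega$, and $u=0$ on $S_Y$.}
\end{equation}
If $x$ is flat, $N>1$, and $\eta\in(0,1)$, then every $Y\in\Gamma_N(x)$ sufficiently close to $x$ is $\eta$-good.
\end{lemma}

\begin{proof}
Let $Y_j\in\Gamma_N(x)$ tend to $x$. It suffices to show that infinitely many $Y_j$ are $\eta$-good. By (i), the distance from $Y_j$ to the tangent plane at $x$ is $(1+o(1))\delta(Y_j)$. Apply a similarity which takes that plane to $\R^n$ and $Y_j$ to $e:=(0,1)$. Let $\Omega_j$, $\delta_j$, and $A_j$ be the transformed set, distance, and matrix. Then $\partial\Omega_j\to\R^n$ and $e\in\Omega_j$. Hence every compact subset of $\ree_+$ eventually lies in $\Omega_j$, and $\delta_j(z,t)\to t$ uniformly on it.

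By (ii), $\osc(A_j,\cdot)\to0$ in $L^2_{\rm loc}(\ree_+)$. So the mean oscillation of $A_j$ tends to zero on every ball of $\ree_+$ whose radius is less than a tenth of the height of its center. Since $\ree_+$ is connected, a subsequence of $A_j$ converges in $L^2_{\rm loc}(\ree_+)$ to a constant elliptic matrix $\bar A$. There is a linear bijection $T$ of $\ree_+$, with $\|T\|+\|T^{-1}\|\le C$, such that $U\circ T$ is harmonic whenever $\dv(\bar A\nabla U)=0$.

Let $S^*$ be the set given by Proposition~\ref{prop:main} for the parameter $\eta'=c\eta$, where $c$ is small. The map $T$ distorts distances and heights by bounded factors. Hence, for large $j$, the finite set $TS^*$ lies in $\Omega_j\cap B(e,C_1\delta_j(e))$ and satisfies \eqref{eq:good1} relative to $\Omega_j$. For the Carleson bound, note that a ball of radius $r$, centered on $\partial\Omega_j$ and meeting $TS^*$, lies in a ball of radius $4r$ centered on $\R^n$.

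The point $Z^*:=T^{-1}e$ stays in a compact subset of $\ree_+$ determined by $n$ and $\Lambda$. So $P_{Z^*}\ge4c_1\one_{Q_0}$ for some $c_1=c_1(n,\Lambda)>0$. Suppose that \eqref{eq:good2} fails for $TS^*$ in $\Omega_j$, for infinitely many $j$. By interior estimates, a subsequence of the offending solutions converges locally uniformly, and weakly in $W^{1,2}_{\rm loc}$, to a solution $U$ of $\dv(\bar A\nabla U)=0$ in $\ree_+$. Then $V:=U\circ T$ is harmonic, $|V|\le1$, $V=0$ on $S^*$, and $|V(Z^*)|\ge1-c_1$. On the other hand, if $g$ denotes the boundary values of $V$, Proposition~\ref{prop:main} gives $|\int_{Q_0}g|\le\eta'\le\frac12$. Therefore
\[
|V(Z^*)|\le\int\big(P_{Z^*}-4c_1\one_{Q_0}\big)|g|+4c_1\Big|\int_{Q_0}g\Big|\le1-2c_1,
\]
which is a contradiction.
\end{proof}

\subsection{A contraction estimate}

\begin{proposition}\label{prop:contract}
Assume the hypotheses of Theorem~\ref{thm:rough} and let $\kappa\ge1$. There are $C$, independent of $\kappa$, and $\tau=\tau(\kappa)>0$ with the following property. For every $X\in\Omega$ with $\delta(X)\le2\diam(\pom)$ and every $\eta>0$, there is a finite set $S\subset\Omega$ such that
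\[
\sep(S)\ge\kappa,\qquad\|S\|_\C\le C,\qquad\m(S)\le\eta,
\]
and $|u(X)|\le(1-\tau)\|u\|_{L^\infty(\Omega)}$ for every bounded solution $u$ vanishing on $S$.
\end{proposition}

\begin{proof}
Let $b$ be as in \eqref{eq:Bourgain}, and fix $N\ge2$ so that the right-hand side of \eqref{eq:Holder} is at most $b/2$. By Lemma~\ref{lem:dichotomy}, one of the following cases occurs.

\smallskip
\noindent\textbf{Case 1:} There is a compact set $K\subset\pom$ with $\sigma(K)=0$ and $\omega_L^X(K)\ge b$.

\smallskip
\noindent\textbf{Case 2:} Some ball $B_0$ contains a Borel set of flat points whose $\omega_L^X$-measure exceeds $b$. Let $\eta'<1/\kappa$ be small, depending on $\eta$ and $B_0$. The sets
\[
\{x\in\pom:\text{every point of $\Gamma_{2N}(x)\cap B(x,\rho)$ is $\eta'$-good}\}
\]
are closed and increase as $\rho\downarrow0$. By Lemma~\ref{lem:good} they cover the flat points. So one of them contains a compact set $K\subset B_0$ with $\omega_L^X(K)\ge b$.

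\smallskip
In either case, take $s<\delta(X)$ small and let
\[
\Sigma:=\{Y\in\Omega:\delta(Y)=s,\ \dist(Y,K)\le Ns\}.
\]
Let $\mathcal Y$ be a maximal subset of $\Sigma$ whose points are at mutual distance at least $s/4$. In Case 1 we put $S_Y:=\{Y\}$ for $Y\in\mathcal Y$. In Case 2 every $Y\in\mathcal Y$ is $\eta'$-good if $s$ is small, and we take $S_Y$ from Lemma~\ref{lem:good}. In both cases \eqref{eq:good2} holds. By Harnack's inequality, there is $c_2>0$ such that
\begin{equation}\label{eq:harnack}
1-u\ge c_2\ \text{ in }B(Y,s/4),\quad\text{if $Lu=0$, $|u|\le1$, and $u=0$ on $S_Y$.}
\end{equation}

Split $\mathcal Y$ into $M=M(n,\Lambda,\kappa)$ classes $\mathcal Y_1,\dots,\mathcal Y_M$, so that points in the same class are at distance at least $(2C_1+\kappa(C_1+1))s$. Let $S_i:=\bigcup_{Y\in\mathcal Y_i}S_Y$. We will show that all the sets $S_i$ satisfy the three bounds in the statement, and that one of them gives the estimate for $u(X)$.

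Since $\delta\le(C_1+1)s$ on $S_Y$, we have $\sep(S_i)\ge\kappa$. The surface balls $\Delta(\hat y,s)$, $Y\in\mathcal Y$, have bounded overlap. By the ADR property,
\[
s^n\,\#\mathcal Y\le C\sigma\big(\{y\in\pom:\dist(y,K)\le(N+2)s\}\big).
\]
In Case 1 the right-hand side tends to $0$ with $s$. In Case 2 it is at most $C\sigma(2B_0)$ for small $s$, and $\m(S_Y)\le\eta's^n$. Thus $\m(S_i)\le\eta$ in both cases, if $\eta'$ and then $s$ are small enough.

Consider next a ball $B(x,r)$ with $x\in\pom$. If $r\le s$, it meets at most one $S_Y$ with $Y\in\mathcal Y_i$, and $\|S_Y\|_\C\le C_1$. If $r>s$, it meets at most $C(r/s)^n$ of these sets, again by the ADR property, and each has mass at most $s^n$. Hence $\|S_i\|_\C\le C$.

Finally, set $\tau:=bc_2/(2M)$. Suppose that for each $i$ there is a solution $u_i$, with $|u_i|\le1$, which vanishes on $S_i$ and satisfies $u_i(X)>1-\tau$. Then $v:=\sum_{i=1}^M(1-u_i)$ is a nonnegative solution with $v(X)<bc_2/2$. By \eqref{eq:harnack}, $v\ge c_2$ on $\Sigma$. Let $w(Y):=\omega_L^Y(K)$. Our choice of $N$ gives $w\le b/2$ at the points of $\{\delta=s\}\cap\Omega$ outside $\Sigma$. Thus
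\[
w\le b/2+v/c_2
\]
on the boundary of $\{Y\in\Omega:\delta(Y)>s\}$. Since $w$ tends to $0$ at infinity, the maximum principle extends this inequality to $X$. We obtain $w(X)<b$, a contradiction. So for some $i$ there is no such $u_i$. Applying this to $\pm u/\|u\|_{L^\infty(\Omega)}$, we see that $S:=S_i$ has the required property.
\end{proof}

\subsection{Conclusion of the proof}

Let $\Omega_0:=\{X\in\Omega:\delta(X)\le2\diam(\pom)\}$. Take a sequence $X_1,X_2,\dots$ which is dense in $\Omega_0$ and in which each term is repeated infinitely often. Apply Proposition~\ref{prop:contract} to $X_i$ to obtain a set $S^i$. This set is nonempty, as the solution $u\equiv1$ shows. We choose the masses inductively so that \eqref{eq:glue} holds with $h_0=\min\{1,\diam(\pom)\}$. By Lemma~\ref{lem:glue}, the set $S:=\bigcup_iS^i$ satisfies $\sep(S)\ge\kappa$ and $\|S\|_\C\le C$.

Let $u$ be a bounded solution vanishing at all but finitely many points of $S$. Then $u$ vanishes on $S^i$ for all large $i$. By density,
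\begin{equation}\label{eq:contract}
|u|\le(1-\tau)\|u\|_{L^\infty(\Omega)}\qquad\text{in }\Omega_0 .
\end{equation}
If $\Omega$ is bounded or $\pom$ is unbounded, then $\Omega_0=\Omega$, and so $u\equiv0$.

In the remaining case, assume that $0\in\pom$ and write $D:=\diam(\pom)$. Then $\Omega\supset\{|X|>D\}$. We add to $S$ the points $W_j:=(0,2D(4\kappa)^j)$, $j\ge1$. This preserves the bound $\sep(S)\ge\kappa$ and increases $\|S\|_\C$ by at most a constant. If $u(W_j)=0$, Harnack's inequality gives $|u|\le(1-c)\|u\|_{L^\infty(\Omega)}$ on the sphere $|X|=|W_j|$. We combine this with \eqref{eq:contract} and the maximum principle in $\{2D<|X|<|W_j|\}$. Letting $j\to\infty$, we get $\|u\|_{L^\infty(\Omega)}\le(1-\min\{\tau,c\})\|u\|_{L^\infty(\Omega)}$. Once more $u\equiv0$. \qed

\section{Proof of Theorem \ref{thm:union}}\label{sec:union}

\subsection{Proof of (a) $\Longrightarrow$ (b)}

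This implication adapts the half-space argument of \cite{CG}. By a diagonal argument and the compactness of bounded families of solutions, we may assume that $S$ is finite. Using \eqref{eq:Holder}, fix $N$ so that $\omega_L^Z(\Delta_Z)\ge9/10$, where $\Delta_Z:=\pom\cap B(Z,N\delta(Z))$.

Order $S$ by nondecreasing $\delta$, and color its points one at a time with $m$ colors. When we reach $Z$, consider the earlier points $Z'$ for which $\Delta_{Z'}$ meets $\Delta_Z$. They lie in $B(\hat z,(2N+2)\delta(Z))$, so their total mass is at most $CC_0\delta(Z)^n$. We give $Z$ the color that has least mass among them. Let $G_Z$ be the union of the sets $\Delta_{Z'}$ over the points of that color just considered. Then
\[
\sigma(G_Z)\le CC_0\,m^{-1}\delta(Z)^n .
\]
If $m$ is large, (a) gives $\omega_L^Z(G_Z)\le1/10$. Within each color the sets $E_Z:=\Delta_Z\setminus G_Z$ are pairwise disjoint, and Lemma~\ref{lem:disjoint} applies. \qed

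\subsection{Proof of (b) $\Longrightarrow$ (a)}

We start with a lemma based on the classical device of averaging over signs, due in this context to Varopoulos.

\begin{lemma}\label{lem:majorant}
If $S$ has interpolation constant at most $M$, there are nonnegative solutions $H_Z$, $Z\in S$, such that $H_Z(Z)\ge1$ and $\sum_{Z\in S}H_Z\le M^2$.
\end{lemma}

\begin{proof}
By compactness we may assume that $S$ is finite. For each choice of signs $\epsilon=(\epsilon_Z)_{Z\in S}$, take a solution with $u_\epsilon(Z)=\epsilon_Z$ and $|u_\epsilon|\le M$. Let $U_Z$ be the average of $\epsilon_Zu_\epsilon$ over all $\epsilon$. Then $U_Z(Z)=1$, and $\sum_ZU_Z^2\le M^2$ by Bessel's inequality.

Exhaust $\Omega$ by smooth bounded open sets $\Omega_i$ containing $S$. Let $H_Z^i$ be the solution in $\Omega_i$ with boundary values $U_Z^2$. Then $H_Z^i\ge U_Z^2$ by Jensen's inequality, and $\sum_ZH_Z^i\le M^2$. It remains to pass to the limit along a subsequence.
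\end{proof}

Let $X\in\Omega$ and $\sigma(E)\le\eta\,\delta(X)^n$. We may assume that $E$ is compact. Take a relatively open set $O\supset E$ with $\sigma(O)\le2\eta\,\delta(X)^n$. Let $\mathcal M$ be the uncentered Hardy-Littlewood maximal operator on $(\pom,\sigma)$. For a small constant $\lambda\in(0,1)$ to be chosen, set
\[
O_k:=\{\mathcal M\one_O>\lambda^k\},\qquad F_k:=\pom\setminus O_k,\qquad k\ge0.
\]
The open sets $O_k$ increase with $k$, they contain $O$ when $k\ge1$, and $\sigma(O_k)\le C\lambda^{-k}\sigma(O)$. Hence $F_k$ meets $\Delta(\hat x,\delta(X)/2)$ for $1\le k\le k_0$, where $k_0=k_0(\eta)\to\infty$ as $\eta\to0$. For these $k$ let
\begin{align*}
D_k&:=\{Y\in\Omega:\dist(Y,F_k)<2\delta(Y)\},\\
\Sigma_k&:=\{Y\in\Omega:\dist(Y,F_k)=2\delta(Y)\}.
\end{align*}
Then $X\in D_k$ and $\partial D_k\subset F_k\cup\Sigma_k$. Let $\mathcal N_k$ be a maximal subset of $\Sigma_k$ in which distinct points satisfy $|Z-Z'|\ge\frac18\max\{\delta(Z),\delta(Z')\}$.

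We claim that
\begin{equation}\label{eq:layers}
\sum_{k=1}^{k_0}\|\mathcal N_k\cap B(x,r)\|_{\m}\le C_0\,r^n,\qquad x\in\pom,\ r>0,
\end{equation}
where $\|\cdot\|_\m:=\m(\cdot)$ and $C_0$ is independent of $X$, $E$, and $\eta$. For $Z\in\mathcal N_k$ let $\Delta^Z:=\Delta(\hat z,\delta(Z)/2)$. Its points satisfy $\delta(Z)/2\le\dist(y,F_k)\le4\delta(Z)$. So $\Delta^Z\subset O_k$, and for fixed $k$ the sets $\Delta^Z$ have bounded overlap.

There is a point of $F_k$ within distance $3\delta(Z)$ of $\hat z$. Therefore $O$ has density at most $C\lambda^k$ in every surface ball of radius at least $\delta(Z)/4$ which meets $\Delta^Z$. If $C\lambda<1$, it follows that
\[
\Delta^Z\cap O_{k-1}\subset\{\mathcal M\one_{O\cap2\Delta^Z}>\lambda^{k-1}\}.
\]
By the weak type inequality, this set has measure at most $C\lambda\,\delta(Z)^n$. We fix $\lambda$ so small that it is at most $\sigma(\Delta^Z)/2$. Then
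\[
\delta(Z)^n\le C\sigma\big(\Delta^Z\cap(O_k\setminus O_{k-1})\big).
\]
The sets $O_k\setminus O_{k-1}$ are pairwise disjoint, and $\Delta^Z\subset\Delta(x,3r)$ if $Z\in B(x,r)$. Summing over $Z$ and $k$ proves \eqref{eq:layers}.

By \eqref{eq:layers}, the set $S:=\bigcup_{k=1}^{k_0}\mathcal N_k$ satisfies $\|S\|_\C\le C_0$, and each of its points belongs to a bounded number of the sets $\mathcal N_k$. Hypothesis (b) and Lemma~\ref{lem:majorant} provide nonnegative solutions with $H_Z(Z)\ge1$ and $\sum_{Z\in S}H_Z\le mM^2$. By Harnack's inequality and the maximality of $\mathcal N_k$, we have $\sum_{Z\in\mathcal N_k}H_Z\ge c$ on $\Sigma_k$. Also, $\omega_L^Y(E)$ tends to $0$ at the points of $F_k$ and at infinity. The maximum principle in $D_k$ yields
\[
\omega_L^X(E)\le C\sum_{Z\in\mathcal N_k}H_Z(X),\qquad1\le k\le k_0 .
\]
Summing over $k$, we conclude that $\omega_L^X(E)\le CmM^2/k_0(\eta)$. The right-hand side tends to $0$ with $\eta$, and this is (a). \qed

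\end{document}
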